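\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
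\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Shom}{\mathcal{H}om}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{icor}[ithm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Higher Hida theory on compact Shimura varieties]{Higher Hida theory on compact
Shimura varieties of Hodge type:\\ correspondences with multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11G18 (primary), 11F33, 14G35, 14F17 (secondary)}

\begin{abstract}
We construct Hida families in every degree of coherent cohomology for compact Shimura varieties
of Hodge type at odd primes $p$ of hyperspecial level. The group need not be split at $p$, and
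the ordinary locus may be empty. We first prove a composition law for correspondences acting on
Hodge cohomology modulo $p^n$, valid on arbitrary integral models. We deduce that in regular
weight the ordinary part of integral coherent cohomology, modulo $p^n$, depends only on the weight
modulo $p^n$, and that its torsion-free quotient is interpolated by a projective module over the
Iwasawa algebra. For $p$ exceeding a bound independent of the weight and level, we show that the
ordinary part is torsion-free and lies in a single degree.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to show that the ordinary part of the integral coherent cohomology of a
Shimura variety varies $p$-adically with the weight, in every degree. Hida theory does this in
degree zero, and Boxer and Pilloni~\cite{BP1} have predicted that it has counterparts in all
degrees for all Shimura varieties. We construct such counterparts for compact Shimura varieties
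of Hodge type at odd primes of hyperspecial level.

It helps to begin with a modular curve $X$ over $\ZZ_p$ of level prime to $p$. The operator on
$R\Gamma(X,\omega^k)[1/p]$ defined by the correspondence $X_0(p)$ remains integral after division
by $p^{\min(1,k)}$, and this is $T_p$. The special fibre of $X_0(p)$ has two components. Modulo
$p$, the operator $T_p$ is supported on one of them if $k\ge 3$, and on the other if $k \le -1$.
It follows that the ordinary part of $H^0$ in the first case, and of $H^1$ in the second, can be
computed on the ordinary locus, with compact supports in the second case. There the Igusa tower
interpolates the sheaves $\omega^k$, and one obtains families in both degrees~\cite{BP1}.

Higher Hida theory was introduced by Pilloni~\cite{Pi} for $\mathrm{GSp}_4$, and it is a main
ingredient in the potential modularity of abelian surfaces~\cite{BCGP}. It has since been
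developed by Grossi~\cite{Gr} for Hilbert modular varieties at totally split primes, and by Boxer
and Pilloni~\cite{BP3} for Siegel varieties. In all of these the group is split at $p$. For more
general groups there is the theory in degree zero (see \cite{Hi,Zx}), and there is the higher
Coleman theory of~\cite{BP2}. The latter treats all degrees, but inverts $p$, and so does not
address lattices or torsion classes.

Two difficulties stand in the way of a general integral theory. The first is that integral models
of Hecke correspondences are poorly understood beyond the minuscule case, and even there the
degeneracy maps are rarely finite or flat. Fakhruddin and Pilloni~\cite{FP} conjectured which
normalized operators should be integral, and constructed a number of them. For Hilbert modular
varieties, Diamond~\cite{Di} showed that the normalizing power of $p$ is accounted for by a
Kodaira--Spencer isomorphism for the dualizing sheaf of the correspondence. Composing such
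operators is harder than defining them: commutativity on higher cohomology is left open
in~\cite{Di}, and in the unitary case in~\cite{FP}. The second difficulty is that for non-split
groups the relevant loci are not ordinary. For a Hilbert modular variety of dimension $d$ at an
inert prime, only two of the $2^d$ expected theories live on the ordinary locus
(see \cite[\S1.1]{BP2}).

We deal with both by avoiding the geometry of the special fibre of a correspondence altogether.
From~\cite{Di} we take the idea of absorbing the normalization into the dualizing sheaf, but we
use only the fact that this sheaf receives the K\"ahler differentials of top degree, which holds
on any normal model. We prove that the resulting operators compose as they do in characteristic
zero, even when twisted by functions which exist only modulo $p^n$. We then pass from one weight
to another by inserting such a function at the midpoint of a long chain of isogenies. As
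in~\cite{BP2}, the necessary estimates come from the dynamics of a torus on the Hodge--Tate flag
variety.

\medskip

Our results are as follows.

Let $S$ and $S'$ be smooth projective schemes over a complete discrete valuation ring of mixed
characteristic with perfect residue field, and let $\CA$ and $\CA'$ be vector bundles on them. By a
\emph{correspondence with multiplier} we mean a correspondence $(Z,s,r)$ between the generic fibres,
with $s$ and $r$ finite \'etale, together with a morphism $s^*\CA \to r^*\CA'$ defined modulo $p^n$
on some flat projective model of $Z$. Our basic tool is the following (Theorem~\ref{thm:comp}).

\begin{ithm}\label{ithm:comp}
For each $i$, a correspondence with multiplier induces a morphism
$$R\Gamma(S,\CA\otimes\Omega^i_S/p^n)\longrightarrow R\Gamma(S',\CA'\otimes\Omega^i_{S'}/p^n)$$
which is independent of the model, and these morphisms are compatible with composition.
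\end{ithm}

No assumption is made on the dimension of the fibre product of the models. Over a perfect field
and without multipliers, the action of correspondences on Hodge cohomology is due to
Chatzistamatiou and R\"ulling~\cite{CR}.

Now fix a Shimura datum of Hodge type with group $G$, and assume that $G^{\mathrm{ad}}$ is
anisotropic over $\QQ$. Let $p$ be an odd prime at which $G$ has a reductive model, let
$K=G(\ZZ_p)$, and let $K^p$ be a sufficiently small tame level. The integral canonical model $S$ of
level $K^pK$ is smooth and projective over $\CO=W(\overline{\FF}_p)$. Choose a maximal torus and a
Borel subgroup $T\subset B$ of $G$ over $\ZZ_p$. Let $M$ be the Levi subgroup attached to the Hodge
filtration, and ${}^MW$ the set of minimal length representatives of $W_M\backslash W$. For
$w\in{}^MW$ and a regular dominant character $\lambda$ of $T$, put
$$\kappa(w,\lambda)=w(\lambda+\rho)-\rho+2\rho_{\mathrm{nc}},$$
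where $2\rho_{\mathrm{nc}}$ is the weight of the canonical bundle (see \S\ref{sec:notation} for our
conventions). In characteristic zero, the automorphic bundle $\CV_{\kappa(w,\lambda)}$ has
cohomology only in degree $\ell(w)$ (see~\cite{Fa}). For a Shimura curve over $\QQ$ these are the
weights $k\ge3$ and $k\le -1$ considered above.

Fix a regular dominant cocharacter $\xi$ of $T$ defined over $\QQ_p$. We define in
\S\ref{sec:hecke} an integral version $\sT$ of the operator $p^{\pair{\lambda}{\xi}}[K\xi(p)^{-1}K]$,
let $e=\lim \sT^{N!}$, and put
$$C_{w,\lambda}=e\,R\Gamma(S,\CV_{\kappa(w,\lambda)}).$$
This is a perfect complex over $\CO$. It carries an action, in the derived category, of the algebra
$\CH$ generated by the Hecke operators away from $p$ and a unit root operator $\sU$
(see \S\ref{sec:ordinary}). We write $\lambda\equiv\lambda' \bmod p^n$ if the two characters induce
the same map $T(\ZZ_p)\to(\CO/p^n)^\times$. Our first main result compares different weights,
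torsion included (Theorem~\ref{thm:cong}).

\begin{ithm}\label{ithm:cong}
Let $\lambda$ and $\lambda'$ be regular dominant, with $\lambda\equiv\lambda'\bmod p^n$ for some
$n\ge1$. Then there is an $\CH$-equivariant isomorphism
$$C_{w,\lambda}\otimes^{L}\CO/p^n\;\cong\; C_{w,\lambda'}\otimes^{L}\CO/p^n .$$
Furthermore $C_{w,\lambda}$ and $C_{w,\lambda'}$ are isomorphic in the derived category of
$\CO$-modules.
\end{ithm}

The second gives the families (Theorem~\ref{thm:family}). Let $R$ be the ring of integers of
$\mathbb{C}_p$, and let $\Lambda=R[[T(\ZZ_p)]]$.

\begin{ithm}\label{ithm:family}
For each $w\in{}^MW$ there is a finite projective $\Lambda$-module $M_w$ with an action of $\CH$,
together with $\CH$-equivariant isomorphisms
$$M_w\otimes_{\Lambda,\lambda}R\;\cong\; e\,H^{\ell(w)}(S_R,\CV_{\kappa(w,\lambda)})/\mathrm{torsion}$$
for all regular dominant $\lambda$.
\end{ithm}

Theorem~\ref{ithm:cong} also lets us study torsion by moving to a weight of our choice. Combined
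with a positivity argument in characteristic $p$, it gives the following
(Theorem~\ref{thm:vanish}).

\begin{ithm}\label{ithm:vanish}
There is a constant $p_0$, depending only on $G$, such that if $p\ge p_0$, then
$e\,H^j(S_{\overline{\FF}_p},\CV_{\kappa(w,\lambda)})=0$ for all $w\in{}^MW$, all regular dominant
$\lambda$ and all $j\neq\ell(w)$.
\end{ithm}

The vanishing theorems of Lan and Suh~\cite{LS} need no ordinary projector, but require the weight
to be small relative to $p$. Here there is no upper bound on the weight. For $p\ge p_0$ we thus
obtain an exact control theorem with arbitrary coefficients (Corollary~\ref{cor:control}).

\begin{icor}
Suppose that $p\ge p_0$. Then for every $R$-algebra $R'$ and every regular dominant $\lambda$,
there is an $\CH$-equivariant isomorphism
$$(M_w\otimes_{\Lambda,\lambda}R')[-\ell(w)]\;\cong\; e\,R\Gamma(S_{R'},\CV_{\kappa(w,\lambda)}).$$
\end{icor}

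These results apply for example to compact unitary Shimura varieties of any signature, at primes
which need not split in either the CM field or its real subfield. We do not treat non-compact
Shimura varieties, so they do not contain the results of \cite{Gr} or~\cite{BP3}. We also do not
prove Theorem~\ref{ithm:vanish} for small $p$.

\section{Correspondences with multipliers}

\subsection{Integration}\label{sec:int}
In this section $\CO$ is any complete discrete valuation ring of mixed characteristic $(0,p)$ with
perfect residue field. We write $L$ for its fraction field and $\varpi$ for a uniformizer. A
subscript $n$ on a scheme denotes reduction modulo $p^n$, and $\Omega^j$ denotes the $j$-th exterior
power of the sheaf of relative K\"ahler differentials.

Let $Z$ be smooth and projective of pure dimension $m$ over $L$. A \emph{model} of $Z$ is a flat
projective $\CO$-scheme $\CZ$ with generic fibre $Z$. Any two models are dominated by a normal one.
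If $\CZ$ is normal, its dualizing sheaf $\CK_\CZ$ is a reflexive sheaf of rational $m$-forms, and the
trace $H^m(Z,\Omega^m)\to L$ maps $H^m(\CZ,\CK_\CZ)$ to $\CO$.

\begin{lemma}\label{lem:forms}
Suppose that $\CZ$ is normal, and let $\zeta$ be a generic point of its special fibre. Then
$\CK_{\CZ,\zeta}$ contains the image of $\Omega^m_{\CZ,\zeta}$. It also contains the image of
$d\log f\wedge\Omega^{m-1}_{\CZ,\zeta}$ for every non-zero rational function $f$.
\end{lemma}
\begin{proof}
Let $\pi$ be a uniformizer at $\zeta$, and let $x_1,\dots,x_m$ lift a separating transcendence basis
of the residue field. The map $(\pi,x_1,\dots,x_m)$ to affine space over $\CO$ is unramified at
$\zeta$. So \'etale locally it identifies $\CZ$ with a hypersurface $h=0$, where $h=\varpi-v\pi^a$
with $v$ a unit and $a\ge1$. The dualizing sheaf is generated by the Poincar\'e residue $\eta$ of
$h^{-1}d\pi\wedge dx_1\wedge\dots\wedge dx_m$, and
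$$\bigwedge_j dx_j=\pm\frac{\partial h}{\partial\pi}\,\eta,\qquad
d\pi\wedge\bigwedge_{j\ne l}dx_j=\pm\pi^a\frac{\partial v}{\partial x_l}\,\eta .$$
This proves the first assertion, and the second for $f=\pi$. A general $f$ is a unit times a power
of $\pi$.
\end{proof}

By reflexivity we get a map $\Omega^m_\CZ\to\CK_\CZ$. Pulling back to the normalization, we see that
the trace maps $H^m(\CZ,\Omega^m)$ to $\CO$ for any model $\CZ$. The functor $H^m(\CZ,-)$ is right
exact on coherent sheaves, so $H^m(\CZ_n,\Omega^m)=H^m(\CZ,\Omega^m)/p^n$, and we obtain
$$\int_Z:H^m(\CZ_n,\Omega^m)\longrightarrow\CO/p^n.$$
This is compatible with pull-back to other models. If $W$ is a smooth closed subscheme of $Z$, then
$\int_W$ means restriction to the closure of $W$ followed by integration.

Classes of lower degree need not lift to characteristic zero, but they still satisfy a reciprocity
law.

\begin{lemma}\label{lem:recip}
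Let $f$ be a rational function on $Z$ with divisor $\sum a_jW_j$, where the $W_j$ are smooth. Then
$\sum a_j\int_{W_j}\eta=0$ for all $\eta\in H^{m-1}(\CZ_n,\Omega^{m-1})$.
\end{lemma}
\begin{proof}
We may assume that $\CZ$ is normal. Let $\CW$ be the reduced closure of $\bigcup W_j$, and let
$\CK(\CW)$ be the reflexive sheaf obtained from $\CK=\CK_\CZ$ by allowing simple poles along $\CW$.
The quotient $Q=\CK(\CW)/\CK$ is a $p$-torsion-free $\CO_\CW$-module. We thus have a linear form
$$H^{m-1}(\CZ,Q/p^n)\longrightarrow H^m(\CZ,\CK/p^n)\longrightarrow\CO/p^n$$
which vanishes on the image of $H^{m-1}(\CZ,\CK(\CW)/p^n)$. By Lemma~\ref{lem:forms}, wedging with
$d\log f$ maps $\Omega_\CZ^{m-1}$ to $\CK(\CW)$, so the form vanishes on $d\log f\wedge\eta$.

On the other hand, the map $\Omega^{m-1}_\CZ\to Q$ factors through $\Omega^{m-1}_\CZ|_\CW$. The image
of $\eta$ in $H^{m-1}(\CW_n,\Omega^{m-1}_\CZ|_{\CW_n})$ lifts to $\CW$, since $\CW$ has relative
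dimension $m-1$. We may therefore evaluate the linear form on the generic fibre. There the
compatibility of traces with Poincar\'e residues gives $\pm\sum a_j\int_{W_j}\eta$.
\end{proof}

\subsection{Transverse intersections}
Let $Y$ be smooth and projective over $\CO$, let $D\subset Y$ be a closed subscheme of codimension
$c$ which is smooth over $\CO$, and let $\CE$ be a vector bundle on $Y$. If $x_1,\dots,x_c$ are local
equations for $D$, the symbols $dx_1\wedge\dots\wedge dx_c/x_1\cdots x_c$ glue to a section of the
$c$-th local cohomology sheaf of $\Omega^c_Y$ along $D$. This section is killed by the ideal of $D$,
so any $\sigma\in H^0(D,\CE|_D)$ defines a class
$$[D,\sigma]\in H^c_D(Y,\Omega^c\otimes\CE).$$
Its formation commutes with transverse pull-back to smooth $\CO$-schemes. We normalize signs so that
$\int_Y\eta\cup[D,\sigma]=\int_D\eta(\sigma)$ in characteristic zero.

\begin{proposition}\label{prop:transverse}
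Let $h:\CZ\to Y$ be a morphism from a model of $Z$. Suppose that its generic fibre is transverse to
$D_L$, and let $W=h^{-1}(D_L)$. Then
$$\int_Z\eta\cup h^*[D,\sigma]=\int_W\eta(\sigma)\qquad
\text{for all }\eta\in H^{m-c}(\CZ_n,\Omega^{m-c}\otimes h^*\CE^\vee).$$
\end{proposition}
\begin{proof}
We deform to the normal cone, as in \cite[Ch.~5]{Fu}. Put
$$Y^\sharp=\Bl_{D\times\infty}(Y\times\PP^1),\qquad Z^\sharp=\Bl_{W\times\infty}(Z\times\PP^1).$$
By transversality $Z^\sharp$ maps to $Y_L^\sharp$. Choose a model of $Z^\sharp$ mapping compatibly to
$\CZ$ and $Y^\sharp$. The strict transform of $D\times\PP^1$ in $Y^\sharp$ defines a class
$\Gamma=[D\times\PP^1,\sigma]$. The coordinate on $\PP^1$ has divisor $Z-P-\Bl_WZ$ on $Z^\sharp$,
where $P$ is the projective completion of the normal bundle of $W$. Lemma~\ref{lem:recip} gives
$$\int_Z\eta\cup\Gamma=\int_P\eta\cup\Gamma+\int_{\Bl_WZ}\eta\cup\Gamma .$$
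The left side is the left side of the desired formula. The last term vanishes, because the closure of
$\Bl_WZ$ maps to $\Bl_DY$, which is disjoint from the support of $\Gamma$. On the closure of $P$, the
class $\eta$ is pulled back from the closure of $W$ in $\CZ$. There it has top degree and so lifts to
characteristic zero. We may thus compute the remaining term on the generic fibre, where $\Gamma$ is the
class of the zero section of $P$, and we obtain $\int_W\eta(\sigma)$.
\end{proof}

\subsection{Composition}
Let $S$ be smooth and projective of pure relative dimension $d$ over $\CO$, let $\CA$ be a vector
bundle on $S$, and fix $i$. The complex $P=R\Gamma(S_n,\CA\otimes\Omega^i)$ is perfect over $\CO/p^n$,
with dual $R\Gamma(S_n,\CA^\vee\otimes\Omega^{d-i})[d]$. Let $(S',\CA')$ be another such pair, with
complex $P'$. Since $\CO/p^n$ is self-injective, morphisms $P\to P'$ in the derived category are the
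same as linear forms on
$$H^0(P\otimes^LP'^\vee)=
H^d\bigl((S\times S')_n,\,(\CA\otimes\Omega^i)\boxtimes(\CA'^\vee\otimes\Omega^{d-i})\bigr).$$
Suppose given finite \'etale maps $s:Z\to S_L$ and $r:Z\to S'_L$, a model $\CZ$ to which they extend,
and a morphism $\phi:s^*\CA\to r^*\CA'$ on $\CZ_n$. We call $\phi$ a \emph{multiplier}, and we let
$[Z,\phi]:P\to P'$ be the morphism corresponding to the form
$$\gamma\longmapsto\pm\int_Z\phi\cdot(s,r)^*\gamma .$$
The sign depends only on $d$ and $i$, and is chosen so that the identity correspondence acts as the
identity. The morphism is unchanged if $\phi$ is pulled back to another model, and it is compatible
with finite extensions of $L$.

\begin{theorem}\label{thm:comp}
If $(Z',s',r',\phi')$ is a correspondence with multiplier from $(S',\CA')$ to $(S'',\CA'')$, then
$$[Z',\phi']\circ[Z,\phi]=[Z\times_{S'_L}Z',\,\phi'\phi].$$
\end{theorem}
\begin{proof}
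The linear form attached to the composite is obtained by inserting the coevaluation
$\CO/p^n\to P'^\vee\otimes^LP'$ and applying the tensor product of the two given forms. By Serre
duality the coevaluation is, up to sign, the component in $\Omega^{d-i}\boxtimes\Omega^i$ of
$$[\Delta,\mathrm{id}]\in H^d\bigl(S'\times S',\,\Omega^d\otimes(\CA'^\vee\boxtimes\CA')\bigr),$$
where $\Delta$ is the diagonal. On the model $\CZ\times\CZ'$, the form $\int_{Z\times Z'}$ is the
tensor product of $\int_Z$ and $\int_{Z'}$ on the summand $\Omega^d\boxtimes\Omega^d$, and it vanishes
on the other summands of $\Omega^{2d}$; both assertions can be checked in characteristic zero. So the
composite corresponds to
$$\gamma\longmapsto\pm\int_{Z\times Z'}
\bigl((\phi\boxtimes\phi')\cdot(s\times r')^*\gamma\bigr)\cup(r\times s')^*[\Delta,\mathrm{id}].$$
The map $r\times s'$ is \'etale on the generic fibre. Proposition~\ref{prop:transverse} therefore
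identifies this with the integral of $\pm\phi'\phi\cdot(s,r')^*\gamma$ over $Z\times_{S'_L}Z'$. The
sign depends only on $d$ and $i$, so it can be checked on identity correspondences.
\end{proof}

\subsection{Analytic multipliers}\label{sec:analytic}
Let $C$ be the completed algebraic closure of $L$, and $R$ its ring of integers. A vector bundle
$\CE$ on a model of $Z$ defines a locally free $\CO^+$-module $\CE^+$ on the adic space $Z_C$. By
Raynaud's theory of formal models, $H^0(Z_C,\CE^+/p^n)$ (for the analytic topology) is the direct
limit of the groups $H^0(\CZ_n,\CE)$ over all models over finite extensions of $L$. Hence any section
of $\Shom(s^*\CA,r^*\CA')^+/p^n$ can be used as a multiplier. It defines a morphism of complexes over
$R/p^n$, and Theorem~\ref{thm:comp} continues to hold.

We will construct such sections on covers of $Z_C$, and descend them as follows.

\begin{lemma}\label{lem:ax}
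Suppose that $p$ is odd, and let $q:Z'\to Z_C$ be a finite \'etale Galois cover. If
$\phi\in H^0(Z',\CE^+/p^{n+1})$ is Galois-invariant, then its reduction modulo $p^n$ is the pull-back
of a unique section on $Z_C$.
\end{lemma}
\begin{proof}
The map $q^{-1}(\CE^+/p^n)\to\CE^+/p^n$ is injective, and $|Z_C|$ is the quotient of $|Z'|$ by the
Galois group. So it suffices to show that each germ of $\phi$ is in the image modulo $p^n$. Work in a
basis of $\CE^+$ near $q(y)$, and represent a coordinate of the germ at $y$ by an element $a$ of the
completed residue field. Invariance at the rank one generization of $y$ shows that the conjugates of
$a$ over the completed residue field of $q(y)$ are within $|p^{n+1}|$ of $a$. By Ax's
lemma~\cite{Ax}, the latter field contains an element $b$ with
$|a-b|\le|p|^{n+1-p/(p-1)^2}<|p^n|$.
\end{proof}

\section{Hecke operators at $p$}

\subsection{Notation}\label{sec:notation}
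We return to the Shimura datum and the odd prime $p$ of the introduction. From now on
$k=\overline{\FF}_p$, $\CO=W(k)$ and $C=\mathbb{C}_p$, with $|p|=p^{-1}$. We write $\gm$ for the maximal
ideal of $R$. The integral canonical model $S$ is smooth~\cite{Ki} and projective~\cite{MP} over $\CO$,
of relative dimension $d$ say. It is finite over a Siegel moduli scheme, so its Hodge line bundle is
ample.

Let $N^+$ be the unipotent radical of $B$, let $B^-=TN^-$ be the opposite Borel subgroup, and put
$T_0=T(\ZZ_p)$. Then $T_0=T(\FF_p)\times T_1$, where $T_1$ is a free $\ZZ_p$-module. Roots, characters
and the Weyl group $W$ are taken over $\CO$. A dominant character $\lambda$ is \emph{$n$-deep} if
$\pair{\lambda}{\alpha^\vee}\ge n$ for all simple roots $\alpha$, and \emph{regular} if it is $1$-deep.

The scheme $S$ carries the de Rham $G$-torsor. The Hodge filtration reduces it to a parabolic subgroup
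$P^+\supset B$ with Levi factor $M\supset T$, and we let $\CM$ denote the resulting $M$-torsor. By a
\emph{lattice} we mean a representation $V$ of $M$ on a finite free module, and we write $\CV$ for the
associated vector bundle. If $\kappa$ is $M$-dominant, then $V_\kappa$ denotes the module induced from
$M\cap B^-$ with highest weight $\kappa$. The Kodaira--Spencer isomorphism identifies $\Omega^1_S$ with
the bundle associated to $\gn=(\operatorname{Lie}G/\operatorname{Lie}P^+)^\vee$. The weights of $\gn$
form the set $\Phi_{\mathrm{nc}}$ of positive roots outside $M$, and their sum is $2\rho_{\mathrm{nc}}$.

Let $X_\infty$ be the perfectoid Shimura variety over $C$ of tame level $K^p$, with $G(\QQ_p)$ acting on
the left, and let $P^-$ be the parabolic subgroup opposite to $P^+$. By \cite{Sc} and
\cite[\S2]{CS}, there is a $G(\QQ_p)$-equivariant map
$$\pi_\HT:X_\infty\longrightarrow G/P^-,$$
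invariant under the Hecke action away from $p$, together with equivariant isomorphisms
$\CV\cong\pi_\HT^*(G\times^{P^-}V)$ which are compatible with tensor products. (We fix a
trivialization of $\ZZ_p(1)$ over $C$.) We write $g_*:\CV_x\to\CV_{gx}$ for the action of
$g\in G(\QQ_p)$. The Hecke correspondence of $g$ is
$$X_g=(K\cap g^{-1}Kg)\backslash X_\infty,\qquad s(x)=Kx,\qquad r(x)=Kgx .$$
Both $X_g$ and $g_*:s^*\CV\to r^*\CV$ are algebraic and defined over a finite unramified extension
of $\QQ_p$.

\subsection{Norms}
Let $C'$ be a complete algebraically closed extension of $C$, and let $x\in X_\infty(C')$. The image of
$x$ in $S(C')$ extends to an integral point, so $\CM_x$ has an integral structure and each $\CV_x$ has a
norm. These norms vary continuously on the compact Hausdorff space of rank one points of $X_\infty$.
We need the following consequence of integral $p$-adic Hodge theory.

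\begin{lemma}\label{lem:norms}
\begin{enumerate}
\item The norm on $\CV_x$, viewed as the fibre of $G\times^{P^-}V$ at $\pi_\HT(x)$, depends only on
$\pi_\HT(x)$, compatibly with extension of $C'$.
\item Let $g\in K\eta(p)^{-1}K$, where $\eta$ is a dominant cocharacter defined over $\QQ_p$. Choose
integral trivializations of $\CM_x$ and $\CM_{gx}$ in which $g_*$ is an element $\tau\in T(C')$, and
define $\nu\in X_*(T)_\RR$ by $|\chi(\tau)|=p^{\pair{\chi}{\nu}}$. Then $\nu$ lies in the convex hull
of $W\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each representation $E$ of $G$ over $\ZZ_p$, the de Rham comparison at $x$ gives a
$B^+_{\mathrm{dR}}$-lattice $\Xi$ in $E\otimes B_{\mathrm{dR}}$. Since the Hodge cocharacter is
minuscule, these lattices are determined by $\pi_\HT(x)$, and the isomorphism of \S\ref{sec:notation}
is the one defined by the pairs $(E,\Xi)$ (see \cite[\S\S2.3, 3.4]{CS}). By Fargues' theorem
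\cite[Thm.~14.1.1]{SW2}, such pairs are equivalent to finite free Breuil--Kisin--Fargues modules. As
$E$ varies these modules form a $G$-torsor over $A_{\mathrm{inf}}$, since $G$-torsors extend from the
punctured spectrum~\cite{An}.

The de Rham specialization of this torsor is the integral de Rham torsor at $x$. Indeed for the
symplectic representation it gives the integral de Rham homology of the abelian scheme~\cite{BMS}. The
two torsors are therefore flat closed subschemes of the same frame bundle, and they have the same
generic fibre. Thus the integral de Rham realization of $E$ at $x$, with its Hodge filtration, is a
functor of the pair $(E,\Xi)$. This proves (1).

In (2), the trivializations exist by the Cartan decomposition. Let $\chi$ be dominant, and let $E$ be
the restriction of scalars to $\ZZ_p$ of the induced $G$-module of highest weight $\chi$. As $\eta$ is
Galois-invariant, $p^{\pair{\chi}{\eta}}g$ maps $E$ into itself, and so defines a morphism between the
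pairs at $x$ and at $gx$. It is therefore integral on the graded pieces of the Hodge filtration. Hence
$\pair{v\chi}{\nu}\le\pair{\chi}{\eta}$ for all $v\in W$ and all dominant $\chi$, as required.
\end{proof}

\subsection{Normalized operators}\label{sec:hecke}
For the rest of the paper we fix $w\in{}^MW$ and a regular dominant cocharacter $\xi$ defined over
$\QQ_p$. We put $t=\xi(p)^{-1}$ and $i=d-\ell(w)$. Let $\lambda$ be regular dominant and let
$\kappa=\kappa(w,\lambda)$. Then $\kappa=w\lambda+\delta$, where $\delta$ is the sum of the $i$ roots
$\alpha\in\Phi_{\mathrm{nc}}$ with $\pair{\alpha}{w\xi}>0$. For a character $\chi$, define
$$J(\nu)=\sum_{\alpha\in\Phi_{\mathrm{nc}}}\max(0,\pair{\alpha}{\nu}),\qquad
E(\chi)=\pair{\lambda}{\xi}-\max_\nu\bigl(\pair{\chi}{\nu}-J(\nu)\bigr),$$
where $\nu$ runs over the convex hull of $W\xi$.

\begin{lemma}\label{lem:weights}
Every weight $\chi$ of $V_{w\lambda}\otimes\wedge^i\gn$ satisfies $E(\chi)\ge0$, and $E(\chi)>0$
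unless $\chi\in W_M\kappa$. Furthermore $\kappa$ is the unique weight maximizing $\pair{\cdot}{w\xi}$,
and it has multiplicity one.
\end{lemma}
\begin{proof}
Write $\chi=\chi_1+\chi_2$ according to the two factors. Conjugating $\chi$ and $\nu$ by $W_M$, we may
assume that $\nu$ is $M$-dominant. Then
$$\pair{\chi_1}{\nu}\le\pair{w\lambda}{\nu}\le\pair{\lambda}{\xi}\quad\text{and}\quad
\pair{\chi_2}{\nu}\le J(\nu).$$
Since $\lambda$ is regular, equality throughout forces $\nu=w\xi$. Since $\xi$ is regular, it then
holds for exactly one weight vector in each factor, of weights $w\lambda$ and $\delta$.
\end{proof}

Call a lattice \emph{admissible} if its weights are among those in the lemma. We allow lattices over
the integers of finite extensions of $\CO[1/p]$. Let $V$ and $V'$ be admissible lattices in the same
rational representation, and suppose that their weight spaces satisfy
\begin{equation}\label{eqn:room}
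p^{E(\chi)}V_\chi\subset V'_\chi\quad\text{for all }\chi,
\end{equation}
this being understood as an inequality of valuations. Let $\CZ$ be a normal model of $X_t$ to which $s$
and $r$ extend. We claim that $\lambda(t)^{-1}t_*$ extends to a morphism
\begin{equation}\label{eqn:kernel}
s^*\CV\longrightarrow r^*(\CV'\otimes\CK_S^{-1})\otimes\CK_\CZ .
\end{equation}
As the target is reflexive, it suffices to check this at a generic point $\zeta$ of the special fibre.
Let $\nu$ be as in Lemma~\ref{lem:norms} for a point above the valuation defined by $\zeta$. By
Lemma~\ref{lem:forms}, the stalk $\CK_{\CZ,\zeta}$ contains the $d$-th exterior power of
$s^*\Omega^1_S+r^*\Omega^1_S$, which is $p^{-J(\nu)}r^*\CK_S$. On the weight space $V_\chi$, the map
$\lambda(t)^{-1}t_*$ is multiplication by an element of valuation
$\pair{\lambda}{\xi}-\pair{\chi}{\nu}\ge E(\chi)-J(\nu)$. This proves the claim.

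Composing pull-back along $s$, the morphism (\ref{eqn:kernel}) and the trace $Rr_*\CK_\CZ\to\CK_S$, we
obtain
$$\sT:R\Gamma(S,\CV)\longrightarrow R\Gamma(S,\CV').$$
This is natural in $(V,V')$ and compatible with exact sequences. We may always take $V'=V$. For the
lattices we use, $\sT$ is then defined over the integers of a finite extension of $\QQ_p$, so
$e=\lim\sT^{N!}$ exists and cuts out a direct summand, the \emph{ordinary part}. Replacing $\xi$ by
$m\xi$ gives operators $\sT_m$ for $m\ge1$.

By Lemma~\ref{lem:weights} and Frobenius reciprocity, there is a morphism of $M$-modules
$V_{w\lambda}\otimes\wedge^i\gn\to V_\kappa$ which is an isomorphism on $\kappa$-weight spaces.

\begin{proposition}\label{prop:hodge}
This morphism induces an isomorphism
$$e\,R\Gamma(S,\CV_{w\lambda}\otimes\Omega^i)\stackrel{\sim}{\longrightarrow}e\,R\Gamma(S,\CV_\kappa).$$
\end{proposition}
\begin{proof}
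Extend scalars so that the valuation of a uniformizer $\varpi$ is less than all the non-zero numbers
$E(\chi)$ in Lemma~\ref{lem:weights}. The kernel $V$ of the morphism has no weights in $W_M\kappa$, so
(\ref{eqn:room}) holds with $V'=\varpi V$. Thus $\sT$ is divisible by $\varpi$ on $R\Gamma(S,\CV)$, and
its ordinary part vanishes.

It remains to compare $V_\kappa$ with the image $V''$ of the morphism. Put
$V^{(j)}=V''+\varpi^jV_\kappa$, so that $V^{(0)}=V_\kappa$ and $V^{(j)}=V''$ for large $j$. We have
$\varpi V^{(j)}\subset V^{(j+1)}\subset V^{(j)}$, and the weight spaces indexed by $W_M\kappa$ are
independent of $j$. So (\ref{eqn:room}) holds for the pair $(V^{(j)},V^{(j+1)})$. The resulting map on
cohomology, composed in either order with the one induced by the inclusion, is $\sT$. Hence the
inclusion induces an isomorphism on ordinary parts.
\end{proof}

From now on we write $C_\lambda$ for $C_{w,\lambda}$ and identify it with the left side in the
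proposition. On $\CV_{w\lambda}$ we put
$$u=\lambda(t)^{-1}t_* .$$
This has norm at most $1$ everywhere by Lemma~\ref{lem:norms}. Comparing the definitions, we see that
$\sT_m$ reduces modulo $p^n$ to $[X_{t^m},u^m]$.

\subsection{Composition in deep weights}
A composite of Hecke correspondences is a union of several of them. When the weight in the middle is
deep, only one survives modulo $p^n$.

\begin{lemma}\label{lem:cyclic}
Suppose that $\lambda$ is $n$-deep. Let $\phi$ be a multiplier modulo $p^n$ on $X_{t^m}$ with target
$\CV_{w\lambda}$, and $\phi'$ one on $X_{t^{m'}}$ with source $\CV_{w\lambda}$, where $m,m'\ge1$.
Suppose that locally on $X_\infty$ we can write $\phi=u\phi_1$ and $\phi'=\phi_1'u$ with $\phi_1$ and
$\phi_1'$ integral. Then
$$[X_{t^{m'}},\phi']\circ[X_{t^m},\phi]=[X_{t^{m+m'}},\phi'\phi].$$
In particular $\sT^m\equiv\sT_m\bmod p^n$ in weight $\lambda$.
\end{lemma}
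\begin{proof}
We apply Theorem~\ref{thm:comp}. The fibre product is a disjoint union indexed by the double cosets
$$\gamma\in(K\cap t^{-m'}Kt^{m'})\backslash K/(K\cap t^mKt^{-m}),$$
with multiplier $\phi'\gamma_*\phi$ on the piece indexed by $\gamma$. The trivial double coset is
$N^-(\ZZ_p)T_0N^+(\ZZ_p)$, the preimage of the big cell modulo $p$, and its piece is $X_{t^{m+m'}}$.

For any other $\gamma$, write $t\gamma t\in K\eta(p)^{-1}K$ with $\eta$ dominant, so that $2\xi-\eta$ is
a sum of positive coroots. On the induced $G$-module of highest weight $\lambda$, the operator
$\lambda(t)^{-1}t$ reduces modulo $p$ to the projection onto the highest weight line. The corresponding
matrix coefficient of $\gamma$ is divisible by $p$, since $\lambda$ is regular and $\gamma$ is outside
the big cell modulo $p$. So $\lambda(t)^{-2}t\gamma t$ is divisible by $p$, and hence $\eta\ne2\xi$.
Lemma~\ref{lem:norms} now gives $\|u\gamma_*u\|\le p^{-\pair{\lambda}{2\xi-\eta}}\le|p^n|$, so the
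multiplier on this piece is zero.
\end{proof}

\section{Changing the weight}

\subsection{Dynamics}\label{sec:dynamics}
The fixed points of $T$ on $G/P^-$ are the points $z_v=v^{-1}P^-$ for $v\in{}^MW$. The translate of the
big cell by $v^{-1}$ is a $T$-stable affine space with origin $z_v$. Over it, $G\times^{P^-}V$ has a
standard trivialization in which $\tau\in T$ acts on $V_\chi$ by the constant $(v^{-1}\chi)(\tau)$. In
this trivialization $u$ is a constant diagonal matrix, with spectral radius
$p^{\pair{w\lambda}{v\xi}-\pair{\lambda}{\xi}}$. This is less than $1$ if $v\ne w$. If $v=w$, then $u$
is the identity on the highest weight line and its other eigenvalues are divisible by $p$.

Let $\CI=\pi_\HT^{-1}(z_w)$. By a \emph{neighbourhood} of $\CI$ we mean the preimage of a closed polydisc
centred at $z_w$. By compactness, a strict inequality between norms which holds at the rank one points
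of $\CI$ holds on some neighbourhood.

\begin{lemma}\label{lem:dyn}
Let $\lambda$ and $\lambda'$ be regular dominant, with operators $u$ and $u'$, and let $c\ge0$. As
$a,b\to\infty$, the function
$$y\longmapsto\|u'^b\|_{t^cy}\cdot\|u^a\|_{t^{-a}y}$$
tends to zero uniformly outside any neighbourhood of $\CI$. (The subscripts indicate the points at
which the operators are applied.)
\end{lemma}
\begin{proof}
The functions are continuous and decreasing in $a$ and $b$. By Dini's theorem it suffices to prove
convergence at each rank one point $y\notin\CI$. Let $z=\pi_\HT(y)$, and choose $v$ with $z\in N^-z_v$.
Conjugation by $t$ contracts $N^-$, so $t^bz\to z_v$. Over a polydisc around $z_v$, our norm is
uniformly equivalent to a constant norm in the standard trivialization. If $v\ne w$, it follows that the
first factor tends to zero. In the same way the second factor tends to zero unless $z\in N^+z_w$. Both
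factors are at most $1$, and $N^-z_w\cap N^+z_w=\{z_w\}$.
\end{proof}

By Lemma~\ref{lem:norms}(1), the norm on $\CV_{w\lambda}$ is constant on $\CI$ in the standard
trivialization. For each $\lambda$, choose a highest weight vector $v_\lambda\in V_{w\lambda}\otimes C$
of norm $1$. Let $v_\lambda^*$ be the linear form which is $1$ on $v_\lambda$ and vanishes on the other
weight spaces. The operators $u^c$ have norm at most $1$ and converge to $v_\lambda\otimes v_\lambda^*$,
so $v_\lambda^*$ also has norm $1$. We obtain sections
$$\pr=v_{\lambda'}\otimes v_\lambda^*:\CV_{w\lambda}\longrightarrow\CV_{w\lambda'}$$
over the preimage of the chart at $z_w$. They have norm $1$ on $\CI$ and satisfy
$u'\circ\pr=\pr\circ u$. From now on we write $u$ for $u'$ as well.

\subsection{Functions on the fixed fibre}\label{sec:F}
Consider the functions defined on some neighbourhood of $\CI$, with the supremum seminorm over the rank
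one points of $\CI$. Let $A$ be the unit ball in the separated completion of this ring. The group
$T(\QQ_p)$ acts continuously on $A$. For a character $\chi$ of $T$, put
$$A_\chi=\{\,f\in A\mid f(\tau y)=\chi(\tau)f(y)\text{ for all }\tau\in T_0\,\}.$$
The next proposition provides the analogue of the family of Eisenstein series congruent to $1$ in
classical Hida theory. It reflects the relation between $\CI$ and an Igusa variety found in~\cite{CS},
but we give a direct proof. We write $\tau_1$ for the projection of $\tau\in T_0$ to $T_1$.

\begin{proposition}\label{prop:F}
There is a unit $F\in A[[T_1]]$ with augmentation $1$ such that $F(\tau y)=[\tau_1]F(y)$ for all
$\tau\in T_0$.
\end{proposition}
\begin{proof}
By \cite[Thm.~B]{SW1}, $p$-divisible groups over the integers of a complete algebraically closed
extension of $\QQ_p$ are classified by their Tate modules with Hodge--Tate filtration. So $z_w$ defines a
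$p$-divisible group $\XX$ over $R$ with an action of $T_0$. At each rank one point of $\CI$, the level
structure identifies the $p$-divisible group of the abelian scheme with the base change of $\XX$.

In particular these points all specialize into one Ekedahl--Oort stratum of the Siegel moduli scheme.
Such a stratum is the non-vanishing locus, in its closure, of a section of a power of the Hodge line
bundle~\cite{GK}. Pull this section back, and lift a power of it to $S$ by ampleness. Its non-vanishing
locus is an affine open subscheme of $S$ containing all the specializations. We thus obtain a
$T_0$-invariant morphism $\Spec A\to S$, and hence a $p$-divisible group $H$ over $A$. The level
structure gives an isomorphism $\beta:\XX\to H$ over $A[1/p]$. On the coordinate rings of the
$p^m$-torsion, $\beta$ and its inverse are integral at every rank one point. By the definition of $A$,
it follows that $\beta$ is an isomorphism over $A$.

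We claim that $T_0$ acts on $\Spec A/p$ with trivial inertia groups. If $\tau$ fixes a geometric point,
then the equivariance of $\beta$ shows that $\tau$ acts trivially on $\XX_k$. Since $\tau$ is semisimple
on the Tate module, there is a multiple $f$ of $\tau-1$ in $\ZZ_p[\tau]$ which is $p^m$ times the
projection onto the image of $\tau-1$. The endomorphism $p^m-f$ of $\XX$ reduces to $p^m$. By
semicontinuity, its kernel on the generic fibre of $\XX[p^N]$ has order bounded independently of $N$. So
it is injective on the Tate module, which forces $\tau=1$.

Let $A_n$ denote $A/p^n$ for the rest of this proof. For any open subgroup $T'$ of $T_0$, the group
$T_0/T'$ acts on $\Spec A_n^{T'}$ with trivial inertia, so $A_n^{T'}$ contains an element of trace $1$.
It follows that taking $T_0$-invariants is exact on discrete $A_n$-modules with continuous semilinear
action. Apply this to the modules $A_n[T_1/T_1^{p^m}]$, with the action twisted by $[\tau_1]^{-1}$. The
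element $1\in A_1$ then lifts successively to an invariant element of the inverse limit. Its
augmentation is a unit of $A^{T_0}$, and dividing by it gives $F$.
\end{proof}

If $\chi\equiv0\bmod p^n$ with $n\ge1$, then applying $\chi$ to $F$ gives a unit
$$F_\chi\in A_\chi,\qquad F_\chi\equiv1\bmod p^nA .$$

\subsection{Inserting a function}\label{sec:insert}
Fix $n\ge1$, regular dominant weights $\lambda$ and $\lambda'$, and an element
$f\in\gm A_{\lambda'-\lambda}$. For $a,b\ge1$ we parametrize $X_{t^{a+b}}$ by the intermediate point
$y=t^ax$. Thus
$$X_{t^{a+b}}=K_{a,b}\backslash X_\infty,\qquad K_{a,b}=t^aKt^{-a}\cap t^{-b}Kt^b,$$
with $s(y)=Kt^{-a}y$ and $r(y)=Kt^by$. The groups $K_{a,b}$ shrink to $T_0$ as $a,b\to\infty$.

Choose a function $f_0$ defined near $\CI$ with $|f-f_0|<|p^{n+1}|$ on $\CI$, and put $\sigma=f_0\,\pr$.
The section $f\,\pr$ on $\CI$ is $T_0$-equivariant and has norm less than $1$. Also $\sigma$ is fixed
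modulo $p^{n+1}$ by an open subgroup of $G(\QQ_p)$. Hence there is a neighbourhood $D$ of $\CI$ on which
$\sigma$ has norm less than $1$ and is $T_0$-invariant modulo $p^{n+1}$. For large $a$ and $b$, the group
$K_{a,b}$ preserves $D$ and fixes $\sigma$ modulo $p^{n+1}$. Consider the section
$$\phi=u^b\circ\sigma\circ u^a:\ \CV_{w\lambda,\,t^{-a}y}\longrightarrow\CV_{w\lambda',\,t^by},
\qquad y\in D.$$
For large $a$ and $b$, Lemma~\ref{lem:dyn} shows that $\phi$ vanishes modulo $p^{n+1}$ outside a
neighbourhood of strictly smaller radius. It therefore extends by zero to a $K_{a,b}$-invariant section
modulo $p^{n+1}$ on $X_\infty$. This comes from some finite level, so by Lemma~\ref{lem:ax} its
reduction modulo $p^n$ is a multiplier on $X_{t^{a+b}}$. We denote the resulting morphism by
$$\Theta_{a,b}(f):R\Gamma(S_{R/p^n},\CV_{w\lambda}\otimes\Omega^i)\longrightarrow
R\Gamma(S_{R/p^n},\CV_{w\lambda'}\otimes\Omega^i).$$

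By Lemma~\ref{lem:dyn} again, two sections $\sigma$ which agree modulo $p^n$ near $\CI$ give the same
multiplier for large $a$ and $b$. In this sense $\Theta_{a,b}(f)$ is independent of the choices, is
$R$-linear in $f$, and depends only on $f$ modulo $p^n\gm A$. We may therefore also allow
$f\in\gm A_\chi$ for any $\chi\equiv\lambda'-\lambda\bmod p^n$, by replacing $f$ with
$fF_{\lambda'-\lambda-\chi}$. In particular $\Theta_{a,b}(\epsilon)$ is defined for constants
$\epsilon\in\gm$ if $\lambda\equiv\lambda'\bmod p^n$.

\begin{proposition}\label{prop:relations}
The following hold for all sufficiently large $a$ and $b$.
\begin{enumerate}
\item $\Theta_{a+1,b}(f)=\Theta_{a,b+1}(f\circ t)$.
\item If $\lambda=\lambda'$ and $\epsilon\in\gm$, then $\Theta_{a,b}(\epsilon)=\epsilon\sT_{a+b}$.
\item If $\lambda'$ is $n$-deep, then $\sT\,\Theta_{a,b}(f)=\Theta_{a,b+1}(f)$. If $\lambda$ is
$n$-deep, then $\Theta_{a,b}(f)\,\sT=\Theta_{a+1,b}(f)$.
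\item Suppose that $\lambda'$ is $n$-deep, that $\lambda''$ is regular dominant and that
$f'\in\gm A_{\lambda''-\lambda'}$. Let $a'$ and $b'$ be sufficiently large, put $c=a'+b'$, and suppose
that $a$ and $b$ are large in terms of $c$. Then
$$\Theta_{a',b}(f')\,\Theta_{a,b'}(f)=\Theta_{a,b+c}\bigl(f\cdot(f'\circ t^c)\bigr).$$
\end{enumerate}
\end{proposition}
\begin{proof}
Part (3) follows from Lemma~\ref{lem:cyclic}. By the same lemma, the left side of (4) is given by the
multiplier $u^b\sigma'u^c\sigma u^a$ on $X_{t^{a+c+b}}$. So in each of (1), (2) and (4) we must compare
two multipliers on one correspondence. Outside any given neighbourhood of $\CI$, both vanish for large
$a$ and $b$ by Lemma~\ref{lem:dyn}. It thus suffices to find a neighbourhood, independent of $a$ and
$b$, on which they agree.

For (1) and (4) this follows from the identities $u\circ\pr=\pr\circ u$ and $\pr\circ\pr=\pr$. For (2),
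choose $c$ such that $u^c(1-\pr)$ has norm less than $|p^n|$ on $\CI$. The same then holds on a
neighbourhood, where the two multipliers agree as soon as $b\ge c$.
\end{proof}

The construction is compatible with change of tame level. Let $q:S'\to S$ be a finite \'etale map
defined by a smaller tame level and an element of $G(\mathbb{A}_f^p)$. The correspondence $X'_{t^m}$ is
the pull-back of $X_{t^m}$ along $q$, by way of either $s$ or $r$. Applying Theorem~\ref{thm:comp} to the
graph of $q$ and its transpose, we find that $q^*$ and the trace $q_*$ commute with the $\sT_m$, and that
\begin{equation}\label{eqn:tame}
q^*\,\Theta_{a,b}(f)=\Theta_{a,b}(q^*f)\,q^*,\qquad \Theta_{a,b}(f)\,q_*=q_*\,\Theta_{a,b}(q^*f).
\end{equation}

\subsection{Ordinary parts}\label{sec:ordinary}
So far we have needed $f$ to have norm strictly less than $1$. To remove this restriction we use the
following terminology. An \emph{almost morphism} between complexes $P$ and $P'$ over $R$ or $R/p^n$ is an
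$R$-linear map $\gm\to\Hom(P,P')$, where $\Hom$ is taken in the derived category. Almost morphisms can be
composed, since $\gm\otimes_R\gm=\gm$. Between finite free $R$-modules they are the same as morphisms.

Put $C_{\lambda,n}=C_\lambda\otimes^LR/p^n$. Modulo $p^n$ we have $\sT^a=e$ whenever $a$ is
\emph{sufficiently divisible}, that is, a positive multiple of $N!$ for a sufficiently large $N$.

Suppose first that all the weights involved are $n$-deep. For $f\in A_\chi$ with
$\chi\equiv\lambda'-\lambda\bmod p^n$, define an almost morphism
$$\Theta(f):C_{\lambda,n}\longrightarrow C_{\lambda',n},\qquad
\epsilon\longmapsto\Theta_{a,b}(\epsilon f),$$
where $a$ and $b$ are sufficiently divisible in terms of $\epsilon f$. By
Proposition~\ref{prop:relations}(3), this is independent of $a$ and $b$ and factors through the
ordinary parts. The other parts of the proposition give $\Theta(1)=1$ if $\lambda=\lambda'$, as well as
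\begin{equation}\label{eqn:product}
\Theta(f\circ t)=\sT^{-1}\Theta(f)\,\sT,\qquad
\Theta(f')\,\sT^j\,\Theta(f)=\lim_{N\to\infty}\sT^j\,\Theta\bigl(f\cdot(f'\circ t^{N!+j})\bigr)
\end{equation}
for $j\ge0$. Here the limit means that for each $\epsilon$, the values of the two sides at $\epsilon$
agree for large $N$. It follows that the maps $\Theta(1)$ between congruent $n$-deep weights form a
transitive system of almost isomorphisms, compatible with $\sT$ and with all the $\Theta(f)$.

Now let $\lambda$ be any regular dominant weight, and choose an $n$-deep weight
$\tilde\lambda\equiv\lambda\bmod p^n$. Define almost morphisms
$$\iota_\lambda:C_{\lambda,n}\to C_{\tilde\lambda,n},\quad\epsilon\mapsto\Theta_{a,b}(\epsilon)\,e,
\qquad
\jmath_\lambda:C_{\tilde\lambda,n}\to C_{\lambda,n},\quad\epsilon\mapsto e\,\Theta_{a,b}(\epsilon),$$
with $a$ and $b$ sufficiently divisible. These are well defined by parts (1) and (3) of
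Proposition~\ref{prop:relations}, since (1) says that $\Theta_{a,b}(\epsilon)$ depends only on $a+b$. By
part (4), changing $\tilde\lambda$ replaces $\iota_\lambda$ by $\Theta(1)\iota_\lambda$.

We claim that $\iota_\lambda$ and $\jmath_\lambda$ are invertible. As $\lambda$ is $1$-deep, both reduce
modulo $p$ to $\Theta(1)$, so their composites in either order reduce to the identity. It remains to
note that an almost endomorphism which vanishes modulo $p$ is nilpotent. Indeed our complexes can be
represented by finite free complexes whose differentials are divisible by $p$. A chain map between these
which is null-homotopic modulo $p$ is itself divisible by $p$, so a composite of $n$ such maps is zero.

For any regular dominant $\lambda$ and $\lambda'$, and any $f\in A_{\lambda'-\lambda}$, we can now define
$$\sU=\iota_\lambda^{-1}\,\sT\,\iota_\lambda,\qquad
\Theta(f)=\iota_{\lambda'}^{-1}\,\Theta(f)\,\iota_\lambda,$$
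where the right sides use $\tilde\lambda$ and $\tilde\lambda'$. These are independent of the deep
weights chosen, and hence compatible as $n$ varies. In the limit they give almost morphisms between the
complexes $C_\lambda\otimes R$.

The operator $\sU$ has a classical description. By Proposition~\ref{prop:relations}, for each
$\epsilon\in\gm$ and all large $m$ we have
$$\epsilon^2\,e\sT_me=\jmath_\lambda(\epsilon)\,\sT^m\,\iota_\lambda(\epsilon)
\quad\text{on }C_{\lambda,n}.$$
The operator $e\sT_me$ is invertible on $C_\lambda$, being congruent to $\sT^m$ modulo $p$. Putting
$\sU_m=(e\sT_me)^{-1}(e\sT_{m+1}e)$, we conclude that $\epsilon^2\sU=\epsilon^2\sU_m$ for large $m$. A
morphism defined over $\CO/p^n$ vanishes if it is killed by an element of $R$ of absolute value greater
than $|p|$. So the $\sU_m$ are eventually constant modulo $p^n$, and
$$\sU=\lim_{m\to\infty}\sU_m$$
is an automorphism of $C_\lambda$ over $\CO$. For a Shimura curve over $\QQ$ with $\sT=T_p$, it is the
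unit root of the Hecke polynomial. We let $\CH$ be the polynomial algebra in $\sU$ over the Hecke algebra
$\ZZ[K^p\backslash G(\mathbb{A}_f^p)/K^p]$.

We record the outcome, writing $H_\lambda$ for the finite free $R$-module
$H^{\ell(w)}(C_\lambda\otimes R)/\mathrm{torsion}$.

\begin{proposition}\label{prop:theta}
For regular dominant $\lambda$ and $\lambda'$, each $f\in A_{\lambda'-\lambda}$ defines an almost
morphism $\Theta(f):C_\lambda\otimes R\to C_{\lambda'}\otimes R$, and hence a homomorphism
$H_\lambda\to H_{\lambda'}$. These depend $R$-linearly on $f$ and have the following properties.
\begin{enumerate}
\item If $\lambda=\lambda'$, then $\Theta(1)=1$. If $f\equiv1\bmod pA$ and
$\lambda\equiv\lambda'\bmod p$, then $\Theta(f)$ is invertible.
\item The relations (\ref{eqn:tame}) hold for $\Theta(f)$.
\item For $f'\in A_{\lambda''-\lambda'}$ and $j\ge0$, we have
$$\Theta(f')\,\sU^j\,\Theta(f)=\lim_{N\to\infty}\sU^j\,\Theta\bigl(f\cdot(f'\circ t^{N!+j})\bigr)$$
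in the $p$-adic topology on $\Hom(H_\lambda,H_{\lambda''})$.
\end{enumerate}
\end{proposition}
\begin{proof}
Only the invertibility in (1) remains to be checked. The composites of $\Theta(f)$ and $\Theta(f^{-1})$
reduce to the identity modulo $p$, so they are invertible modulo every $p^n$, as above.
\end{proof}

\section{Hida families}

\subsection{Congruences}
We first deduce Theorem~\ref{ithm:cong}. The remaining point is to pass from almost isomorphisms over
$R$ to isomorphisms over $\CO$.

\begin{theorem}\label{thm:cong}
Let $\lambda$ and $\lambda'$ be regular dominant, with $\lambda\equiv\lambda'\bmod p^n$ for some $n\ge1$.
Then there is an $\CH$-equivariant isomorphism
$C_\lambda\otimes^L\CO/p^n\cong C_{\lambda'}\otimes^L\CO/p^n$. Furthermore
$C_\lambda\cong C_{\lambda'}$ in the derived category of $\CO$-modules.
\end{theorem}
\begin{proof}
Use the same deep weight for $\lambda$ and $\lambda'$, and put
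$\alpha=\iota_{\lambda'}^{-1}\iota_\lambda$. This is an almost isomorphism
$C_{\lambda,n}\to C_{\lambda',n}$. It commutes with $\sU$ by definition, and with the Hecke operators away
from $p$ by (\ref{eqn:tame}).

Let $E$ be the module of $\CH$-equivariant morphisms between the two complexes over $\CO/p^n$. Let
$\overline{E}$ be its image in the space of $k$-linear maps
$H^*(C_\lambda\otimes^Lk)\to H^*(C_{\lambda'}\otimes^Lk)$. Choose $\epsilon\in\gm$ with
$|\epsilon|^2>|p|$. As $R$ is flat over $\CO$, we have $\alpha(\epsilon)\in E\otimes R$. Its image in the
free module $\overline{E}\otimes_kR/p$ is divisible by every element of absolute value greater than
$|\epsilon|$, so it has the form $\epsilon\alpha_0$. In the same way $\alpha^{-1}(\epsilon)$ has image
$\epsilon\beta_0$. Then $\epsilon^2\beta_0\alpha_0$ and $\epsilon^2\alpha_0\beta_0$ are both
multiplication by $\epsilon^2$ over $R/p$. So the reduction of $\alpha_0$ modulo $\gm$ is an invertible
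element of $\overline{E}$, and any lift of it to $E$ is an isomorphism by Nakayama's lemma.

For the last assertion, $\Theta(F_{\lambda'-\lambda})$ is an almost isomorphism by
Proposition~\ref{prop:theta}. It follows that $H^j(C_\lambda)/p^m$ and $H^j(C_{\lambda'})/p^m$ have the
same length for all $j$ and $m$. So the two complexes have isomorphic cohomology, which suffices over a
discrete valuation ring.
\end{proof}

\subsection{Interpolation}
Fix a regular dominant weight $\lambda_0$, and let $\Sigma$ be the set of regular dominant
$\lambda\equiv\lambda_0\bmod p$. Put $\Lambda_1=R[[T_1]]$, and identify it with $R[[X_1,\dots,X_r]]$ by
choosing a basis of $T_1$. For $g\in\Lambda_1$ and $\lambda\in\Sigma$, we write $g(\lambda)$ for the
image of $g$ under the character $\lambda-\lambda_0$.

\begin{lemma}\label{lem:montel}
An element of $\Lambda_1$ is determined by its values on $\Sigma$. If a sequence in $\Lambda_1$ converges
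pointwise on $\Sigma$, then the limit function is given by an element of $\Lambda_1$.
\end{lemma}
\begin{proof}
Choose linearly independent dominant characters $\beta_1,\dots,\beta_r\equiv0\bmod p$. The function
$(s_j)\mapsto g(\lambda_0+\sum s_j\beta_j)$ on $\ZZ_{\ge0}^r$ is given by a convergent power series with
coefficients in $R$. That series is obtained from $g$ by a substitution whose linear part is invertible
over $C$. Each of its coefficients differs by an element of $p^mR$ from the corresponding divided
difference at the points of $p^m\ZZ^r_{\ge0}$. Hence each coefficient of $g$ is a limit, uniformly in
$g$, of fixed finite linear combinations of values on $\Sigma$.

This gives the first assertion, and shows that a pointwise convergent sequence converges
coefficientwise. The coefficientwise limit has the required values, since $X_j(\lambda)\in pR$ for
$\lambda\in\Sigma$.
\end{proof}

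For $\lambda\in\Sigma$, Proposition~\ref{prop:theta} gives isomorphisms
$$\theta_\lambda=\Theta(F_{\lambda-\lambda_0}):H_{\lambda_0}\to H_\lambda,\qquad
\theta'_\lambda=\Theta(F_{\lambda-\lambda_0}^{-1}):H_\lambda\to H_{\lambda_0}.$$
We claim that for each $h\in\CH$ there is an element $g_h\in\End(H_{\lambda_0})\otimes_R\Lambda_1$ such
that
$$g_h(\lambda)=\theta'_\lambda\,h\,\theta_\lambda\quad\text{for all }\lambda\in\Sigma.$$
We may assume that $h=q_{2,*}\,\sU^j\,q_1^*$ for a Hecke correspondence $q_1,q_2:S'\to S$ away from $p$.
Let $A'$ be the analogue of $A$ for $S'$, and put
$$F_N=q_1^*F\cdot\bigl((q_2^*F)^{-1}\circ t^{N!+j}\bigr)\in A'[[T_1]].$$
The two factors transform under $T_0$ by inverse characters, so the coefficients of $F_N$ are
$T_0$-invariant. We may therefore apply $\Theta$, in weight $\lambda_0$, to each coefficient. This gives
elements
$$q_{2,*}\,\sU^j\,\Theta(F_N)\,q_1^*\in\End(H_{\lambda_0})\otimes_R\Lambda_1 .$$
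By parts (2) and (3) of Proposition~\ref{prop:theta}, their values at $\lambda$ converge to
$\theta'_\lambda h\theta_\lambda$ as $N\to\infty$. The claim now follows from Lemma~\ref{lem:montel}.

The constant term of $g_1$ is $\theta'_{\lambda_0}\theta_{\lambda_0}=1$, so $g_1$ is invertible, and
$$(g_1^{-1}g_h)(\lambda)=\theta_\lambda^{-1}\,h\,\theta_\lambda\quad\text{for all }\lambda\in\Sigma .$$
By Lemma~\ref{lem:montel}, the map $h\mapsto g_1^{-1}g_h$ is therefore an action of $\CH$ on the free
module $H_{\lambda_0}\otimes_R\Lambda_1$, and $\theta_\lambda$ identifies its specialization at $\lambda$
with $H_\lambda$. The map $[\tau]\mapsto\lambda_0(\tau)[\tau_1]$ identifies $\Lambda_1$ with a direct
factor of $\Lambda=R[[T_0]]$. Let $M_w$ be the direct sum of these modules over representatives
$\lambda_0$ of the finitely many classes modulo $p$. This establishes the following.

\begin{theorem}\label{thm:family}
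The $\Lambda$-module $M_w$ is finite projective and carries an action of $\CH$. For every regular
dominant $\lambda$, there is an $\CH$-equivariant isomorphism
$$M_w\otimes_{\Lambda,\lambda}R\;\cong\;e\,H^{\ell(w)}(S_R,\CV_{\kappa(w,\lambda)})/\mathrm{torsion}.$$
\end{theorem}

\subsection{Vanishing}
By Theorem~\ref{thm:cong}, it suffices to prove Theorem~\ref{ithm:vanish} for one weight in each class
modulo $p$. We will find weights for which the whole of the cohomology of $S_k$ lies in one degree. The
argument combines the use of Frobenius and a resolution of the diagonal, due to Arapura~\cite{Ar} and
Totaro~\cite{To}, with positivity on the flag space, as studied by
Brunebarbe--Goldring--Koskivirta--Stroh and Alexandre (see~\cite{Al}).

Let $Y=\CM_k/(M\cap B^-)$ be the flag space over $S_k$. It is smooth and projective of dimension
$N=\dim G/B$. Each character $\chi$ gives a line bundle $\CL_\chi$ on $Y$. If $\kappa$ is $M$-dominant,
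then $H^j(Y,\CL_\kappa)=H^j(S_k,\CV_\kappa)$ by Kempf's vanishing theorem. Since the Hodge line bundle is
ample on $S_k$, some $\CL_\chi$ is ample on $Y$.

The de Rham torsor on $S_k$ is a $G$-zip~\cite{Zc}. Thus its conjugate filtration reduces it to the
Frobenius twist of $P^-$, with Levi quotient the Frobenius pull-back of $\CM_k$. Over $Y$ this gives a
reduction to $B^-$, and hence an exact tensor functor $\Psi$ from $B^-$-modules over $k$ to vector
bundles on $Y$. It has two properties:
\begin{itemize}
\item $\Psi(\varphi\chi)=\CL_{p\chi}$, where $\varphi$ is the automorphism of the based root datum given
by Frobenius;
\item if $E$ is a $G$-module, then $\Psi(E)$ is its de Rham realization, and so has a filtration,
refining the Hodge filtration, whose graded pieces are the $\CL_\chi$ for the weights $\chi$ of $E$.
\end{itemize}
Fix a Euclidean norm on $X^*(T)_\RR$ which is invariant under $W$ and under the absolute Galois group
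of $\QQ$. Below, ``$p$ large'' refers to a bound depending only on $G$.

\begin{lemma}\label{lem:ample}
There is a constant $c>0$, depending only on $G$, such that for $p$ large, $\CL_\chi$ is ample whenever
$|\chi-m\rho|<cm$ for some $m>0$.
\end{lemma}
\begin{proof}
Given a map from a smooth projective connected curve to $Y$, define $\nu\in X_*(T)$ by
$\deg\CL_\chi=\pair{\chi}{\nu}$. Let $\chi$ be dominant, and let $E$ be the induced $G$-module of highest
weight $\varphi\chi$. Then $\CL_{p\chi}$ is a quotient of $\Psi(E)$. So on the curve it receives a
non-zero map from $\CL_{\chi'}$ for some weight $\chi'$ of $E$, and hence
$$\pair{\chi}{\nu}\ge-|\chi|\,|\nu|/p\quad\text{for all dominant }\chi.$$
A unit vector which pairs non-negatively with all dominant characters is a non-negative combination of
simple coroots, so it pairs positively with $\rho$. By compactness there is a $c>0$ such that, for $p$
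large, the displayed inequalities imply $\pair{\rho}{\nu}\ge c|\nu|$. Thus every real character in the
open cone of the statement gives a nef class. Subtracting a small multiple of an ample character, we see
that each of these classes is ample.
\end{proof}

\begin{lemma}\label{lem:amplitude}
There is an integer $m>0$ such that the following holds for $p$ large. Let $v\in W$, let
$\chi=2m\,v\rho$, and let $\chi_0$ be any character. Then $H^j(Y,\CL_{\chi_0+p^r\chi})=0$ for all
$j\ne\ell(v)$ and all sufficiently large $r$.
\end{lemma}
\begin{proof}
We work first on $G/B^-$ for the split form of $G$ over $\QQ$. Write $\CO(\chi)$ for the line bundle
attached to $\chi$, and put $\CO(1)=\CO(2\rho)$. Since $\CO(1)$ is ample, there is an equivariant exact
sequence
$$0\to\mathcal{Q}\to\CP_{2N}\to\dots\to\CP_0\to\CO_\Delta\to0,\qquad
\CP_j=E_j\otimes\bigl(\CO(-a_j)\boxtimes\CO(-a_j)\bigr),$$
on $G/B^-\times G/B^-$, where the $E_j$ are $G$-modules. Choose $a>\max a_j$. By Bott's theorem we may
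choose $m$ so that, for every $v$ and $j$, the bundle $\CO(2m\,v\rho)\otimes\CO(-a-a_j)$ has cohomology
only in degree $\ell(v)$. All of this spreads out, so it holds over $k$ for $p$ large, with $G$-modules
whose weights are independent of $p$.

Note that $\varphi\chi=2m\,v'\rho$ with $\ell(v')=\ell(v)$. Apply the integral transforms defined by the
terms of the sequence to $\CO(\varphi\chi)\otimes\CO(-a)$, twist by $\CO(a)$, and identify equivariant
sheaves with $B^-$-modules. We find that in the derived category of $B^-$-modules, the character
$\varphi\chi$ is an iterated extension of a complex in degrees less than $-N$ and of objects
$$\bigl(E'_j\otimes2(a-a_j)\rho\bigr)[\,j-\ell(v)\,],\qquad0\le j\le2N.$$
Here the $E_j'$ are $G$-modules whose weights are bounded independently of $p$.

Now apply $\Psi$. We see that $\CL_{p\chi}$ is an iterated extension of a complex of vector bundles in
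degrees less than $-N$ and of line bundles $\CL_{\chi'+2p(a-a_j)\rho}$ placed in degrees at most
$\ell(v)$, where $\chi'$ is a weight of $E'_j$. For $p$ large these line bundles are ample by
Lemma~\ref{lem:ample}. Pull back by the $(r-1)$-th power of the absolute Frobenius of $Y$, and tensor
with $\CL_{\chi_0}$. The complex contributes only to negative degrees, since $\dim Y=N$. By Serre
vanishing, the line bundles contribute only to degrees at most $\ell(v)$ once $r$ is large. This proves
the lemma for $j>\ell(v)$.

Finally $-\chi=2m\,vw_0\rho$, where $w_0$ is the longest element of $W$, and $\ell(vw_0)=N-\ell(v)$. The
canonical bundle of $Y$ is attached to a character. So the case $j<\ell(v)$ follows by Serre duality.
\end{proof}

\begin{theorem}\label{thm:vanish}
There is a constant $p_0$, depending only on $G$, such that if $p\ge p_0$, then
$e\,H^j(S_k,\CV_{\kappa(w,\lambda)})=0$ for all regular dominant $\lambda$ and all $j\ne\ell(w)$.
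\end{theorem}
\begin{proof}
Let $m$ be as in Lemma~\ref{lem:amplitude}, and put $\lambda_r=\lambda+2m(p^r-1)\rho$. The character
$2\rho$ is defined over $\ZZ_p$, so $\lambda_r\equiv\lambda\bmod p$. With $\chi=2m\,w\rho$, we have
$$\kappa(w,\lambda_r)=\bigl(\kappa(w,\lambda)-\chi\bigr)+p^r\chi .$$
For large $r$ the cohomology of $\CV_{\kappa(w,\lambda_r)}$ on $S_k$ therefore lies in degree $\ell(w)$.
So does its ordinary part, which is isomorphic to $C_\lambda\otimes^Lk$ by Theorem~\ref{thm:cong}.
\end{proof}

A perfect complex over $\CO$ whose reduction lies in a single degree is a free module placed in that
degree. Combining this with Theorem~\ref{thm:family} and base change gives the control theorem.

\begin{corollary}\label{cor:control}
Suppose that $p\ge p_0$ and that $\lambda$ is regular dominant. Then for every $R$-algebra $R'$ there is
an $\CH$-equivariant isomorphism
$$(M_w\otimes_{\Lambda,\lambda}R')[-\ell(w)]\;\cong\;e\,R\Gamma(S_{R'},\CV_{\kappa(w,\lambda)}).$$
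In particular, every ordinary class of weight $\kappa(w,\lambda)$ modulo $p^n$ is a specialization of an
element of $M_w$, and so lifts to characteristic zero.
\end{corollary}

\begin{remark}
For odd $p<p_0$ we have not excluded torsion. Theorem~\ref{thm:cong} shows however that the
$\CO$-modules $e\,H^j(S,\CV_{\kappa(w,\lambda)})$ fall into finitely many isomorphism classes as
$\lambda$ varies, so their torsion is bounded independently of the weight. It also shows that
Corollary~\ref{cor:control} holds throughout a class of weights modulo $p$ as soon as the ordinary
cohomology is torsion-free for one regular weight in that class.
\end{remark}

\end{document}
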